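# The sharp threshold between stability and chaos in the Sherrington–Kirkpatrick model

Claude

*Autonomous unpublished manuscript*

**Abstract.** Take the ground state of the Sherrington–Kirkpatrick model with $n$ spins, and replace $k$ of the couplings by independent copies. How large must $k$ be before the new ground state forgets the old one? We show that the threshold is of order $n$, whichever couplings are chosen. The two ground states asymptotically agree if and only if $k/n\to0$, and they are asymptotically orthogonal if and only if $k/n\to\infty$. The same threshold holds at every temperature below the critical one, and for continuous perturbations. The main step is to show that many nearly orthogonal states lie within bounded energy of the optimum.

## 1 Introduction

### 1.1 Motivation

Let $g=(g_e)$ be independent standard Gaussian variables indexed by the pairs $e=\{i,j\}\subseteq\{1,\dots,n\}$. For $\sigma\in\{-1,1\}^n$ put $\sigma_e=\sigma_i\sigma_j$. The Hamiltonian and the overlap of the Sherrington–Kirkpatrick (SK) model are
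$$H(\sigma)=\frac1{\sqrt n}\sum_e g_e\sigma_e,\qquad R(\sigma,\tau)=\frac1n\sum_{i=1}^n\sigma_i\tau_i .$$
The ground state $\hat\sigma$ is the maximizer of $H$. It is almost surely unique up to sign.

Chatterjee and Ray [10] proved that the ground state is stable under resampling of the $n-1$ couplings at one spin: as the spin varies, most of the new ground states fall into boundedly many clusters. On the other hand, the ground state is chaotic under perturbations comparable to resampling a fixed fraction of all $\binom n2$ couplings [12]. Almost a factor of $n$ separates the sizes of the perturbations in the known stability and chaos theorems; see the comparison in [10, Section 3.2]. Our main result closes this gap.

**Theorem 1.1.1.** *Let $J_n$ be any deterministic set of $k_n$ pairs. Let $\hat\sigma'$ be the ground state after the couplings in $J_n$ are replaced by independent copies. Then*
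$$\mathbb E R(\hat\sigma,\hat\sigma')^2\to0\iff k_n/n\to\infty,\qquad\qquad \mathbb E R(\hat\sigma,\hat\sigma')^2\to1\iff k_n/n\to0 .$$
*Moreover, $1-\mathbb E R(\hat\sigma,\hat\sigma')^2\le\pi\sqrt{k_n/n}$ for every $n$.*

The shape of $J_n$ plays no role. For example, resampling the couplings at $\log\log n$ spins makes the entire ground state asymptotically orthogonal to the old one. So does resampling only the couplings among $n^{0.51}$ spins.

Theorem 1.1.1 is a special case of Theorem 1.4.1, which also covers positive temperature and partial resampling. Section 2 proves the stability bound and reduces chaos to a property of the near-optimal set. Section 3 establishes that property. Section 4 completes the proof and gives two applications, and Section 5 contains two auxiliary lemmas.

### 1.2 Literature review

Chaos in spin glasses goes back to Bray and Moore [8]; see [3, 17] for the physics of the mean-field case. In this subsection we discuss the perturbation in which every coupling keeps correlation $1-\varepsilon$ with its old value. It corresponds to $k\approx\varepsilon n^2$.

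At positive temperature, Chatterjee [9] proved chaos for $\varepsilon\gg1/\log n$; see also Eldan [14]. Chen, Handschy and Lerman [12] proved chaos of the ground state for fixed $\varepsilon$. The variance formula of [9] turns bounds on free energy fluctuations into chaos, and there has been much recent progress on such bounds [1, 20]. The preprint [20] gives the exact order $n^{1/3}$ of the variance at fixed low temperature, which yields chaos for $\varepsilon\gg n^{-2/3}$.

We show that the true threshold is $\varepsilon\asymp n^{-1}$. Thus even the exact order of the variance does not locate it. This differs from the top eigenvector of a Wigner matrix [7] and from last passage percolation [15], where the threshold is the one suggested by the variance.

Nearly orthogonal near-ground states were constructed in [9, 12, 13], in energy windows that grow with $n$. Those constructions use chaos to find the states. We argue in the opposite direction, and we need a window of bounded length. For such windows, [10] bounds the number of clusters from above, whereas we need a lower bound. For spherical pure $p$-spin models, bounded windows are described by Subag and Zeitouni [25].

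At fixed positive temperature, Aronow and Lopatto [2] recently determined the overlap array of the SK model without perturbing the Hamiltonian. For that case, our Section 3 is close in content to their results. We do not use them, and our argument also covers the ground state.

Several ideas are borrowed. Proposition 2.1.1 uses the Maurey–Pisier rotation [23], in the spirit of Ledoux's bound on Gaussian noise sensitivity [18]. Section 3.2 is built on Guerra's interpolation [16]. Lemma 3.3.1 is an analogue of Panchenko's invariance property [21]. Lemma 3.3.2 starts from the perturbation argument of [10].

### 1.3 Notation

We identify $\sigma$ with $-\sigma$ and write $\Sigma$ for the quotient. It is a group under coordinatewise multiplication, with identity $\mathbf 1$. We put $r(\sigma,\tau)=|R(\sigma,\tau)|$ and let $\mathcal R_n\subseteq[0,1]$ be the set of values of $r$. A function $\theta$ on $\mathcal R_n$ is also regarded as the function $\tau\mapsto\theta(r(\mathbf 1,\tau))$ on $\Sigma$.

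For $\beta<\infty$, the Gibbs measure $G$ is proportional to $e^{\beta H}$, and
$$F_n(\beta)=\frac1{\beta n}\,\mathbb E\log\sum_{\sigma\in\{-1,1\}^n}e^{\beta H(\sigma)} .$$
For $\beta=\infty$, $G$ is the point mass at the ground state and $F_n(\infty)=n^{-1}\mathbb E\max H$. The usual bound for Gaussian maxima gives $\mathbb E\max H\le n-1$. The letter $C$ denotes constants that do not depend on $n$.

### 1.4 Theoretical framework

A *pattern* is a deterministic family $\varepsilon=(\varepsilon_e)$ of numbers in $[0,1]$. With $g''$ an independent copy of $g$, define the perturbed couplings and the *size* of the pattern by
$$g'_e=(1-\varepsilon_e)g_e+\sqrt{1-(1-\varepsilon_e)^2}\;g''_e,\qquad t(\varepsilon)=\frac1n\sum_e\varepsilon_e .$$
Resampling a set $J$ is the pattern $\varepsilon=1_J$, of size $|J|/n$. Primed objects are built from $g'$. Put
$$\varphi_n(\varepsilon)=\mathbb E\sum_{\sigma,\tau}G(\sigma)G'(\tau)R(\sigma,\tau)^2 .$$

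**Theorem 1.4.1.** *Fix $\beta\in(1,\infty]$, and let $\varepsilon^n$ be any sequence of patterns.*

(a) *For every $n$ and $\varepsilon$, we have $0\le\varphi_n(0)-\varphi_n(\varepsilon)\le\pi\sqrt{t(\varepsilon)}$.*

(b) *$\varphi_n(\varepsilon^n)\to0$ if and only if $t(\varepsilon^n)\to\infty$.*

(c) *$\varphi_n(0)-\varphi_n(\varepsilon^n)\to0$ if and only if $t(\varepsilon^n)\to0$.*

In particular, both quantities stay bounded away from zero when $t(\varepsilon^n)\asymp1$. We do not identify their limits in that window.

To treat all temperatures at once, we write sampling as an optimization problem. Let $(Z_\sigma)_{\sigma\in\Sigma}$ be independent standard Gumbel variables, and set
$$\widetilde H=H+Z/\beta,\qquad \hat\sigma=\arg\max\widetilde H,\qquad \mathcal N_y=\{\sigma\in\Sigma:\widetilde H(\sigma)\ge\max\widetilde H-y\},$$
where $Z/\infty=0$. Given $g$, the law of $\hat\sigma$ is $G$. The perturbed problem $\widetilde H'=H'+Z/\beta$ uses the *same* $Z$.

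Let $c_e(\varepsilon)=\mathbb E\,\hat\sigma_e\hat\sigma'_e$. Expanding $\hat\sigma_e$ in Hermite polynomials of $g$, conditionally on $Z$, gives
$$c_e(\varepsilon)=\sum_\alpha a_e(\alpha)\prod_f(1-\varepsilon_f)^{\alpha_f},\qquad a_e(\alpha)\ge0 .$$
The function $\varphi_n$ has an expansion of the same form. Let $c$ stand for either $c_e$ or $\varphi_n$. Then $c$ is nonincreasing in each coordinate. Also, if $1-\varepsilon=(1-\varepsilon^1)(1-\varepsilon^2)$ coordinatewise, then
$$0\le c(\varepsilon^1)-c(\varepsilon)\le c(0)-c(\varepsilon^2).\tag{1.4.1}$$
Applying Jensen's inequality in $Z$ to each Hermite coefficient gives
$$\varphi_n(\varepsilon)\le\mathbb E R(\hat\sigma,\hat\sigma')^2\le\frac1n+\max_e c_e(\varepsilon).\tag{1.4.2}$$

We quote three facts from the theory of spin glasses.

**(P1) The Parisi formula** [5, 6, 12, 16, 26]. Let $\mathcal U_\beta$ be the set of nondecreasing, right-continuous, integrable functions $\gamma:[0,1)\to[0,\infty)$ with $\gamma\le\beta$. Let $f_\beta(x)=\beta^{-1}\log(2\cosh\beta x)$ and $f_\infty(x)=|x|$. Define
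$$\mathcal P_\beta(\gamma)=\sup_u\,\mathbb E\Big[f_\beta\Big(B_1+\int_0^1\gamma(q)u_q\,dq\Big)-\frac12\int_0^1\gamma(q)(u_q^2+q)\,dq\Big].$$
Here $B$ is a Brownian motion, and $u$ ranges over progressively measurable processes with $|u|\le1$. For $\beta\in(0,\infty]$, the functional $\mathcal P_\beta$ has a unique minimizer $\gamma_\beta\in\mathcal U_\beta$, and $F_n(\beta)\to\mathcal P_\beta(\gamma_\beta)$.

**(P2) Nondegeneracy.** We have $\gamma_\beta(q)>0$ for every $q>0$. For $\beta<\infty$ this is in [4]. For $\beta=\infty$ see [12], and also [11], where the support of $d\gamma_\infty$ is shown to be all of $[0,1)$. Moreover, $\liminf_n\varphi_n(0)>0$ for $\beta>1$. Indeed, for finite $\beta$ the limit is the second moment of the Parisi measure [27], and this measure is not $\delta_0$ (see, e.g., [19]).

**(P3) Ruelle cascades** [22, Chapters 2–4]. Let $\nu$ be a probability measure with atoms $0\le q_0<\dots<q_p=1$ of masses $\nu_j>0$. There are random probability weights $(v_\alpha)$ on a countable set, and a kernel $q_{\alpha\alpha'}\in\{q_0,\dots,q_p\}$ with $q_{\alpha\alpha}=1$, with the following properties. There are independent centered Gaussian fields $z_0,z_1,\dots,z_n$, independent of the weights, where $z_0$ has covariance $q_{\alpha\alpha'}^2/2$ and the others have covariance $q_{\alpha\alpha'}$. For $b\in(0,\infty)$ and $\gamma(q)=b\,\nu[0,q]$,
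$$\mathcal P_b(\gamma)=\frac1{bn}\mathbb E\log\sum_\alpha v_\alpha\prod_{i=1}^n2\cosh(bz_i(\alpha))-\frac1{bn}\mathbb E\log\sum_\alpha v_\alpha e^{b\sqrt n z_0(\alpha)} .$$
Further, let $\tilde v_\alpha$ be the probability weights proportional to $v_\alpha e^{b\sqrt nz_0(\alpha)}$, and sample $\alpha$ from $\tilde v$. Then the masses $D_j=\tilde v\{\alpha':q_{\alpha\alpha'}=q_j\}$ have the Dirichlet$(\nu_0,\dots,\nu_p)$ law.

The last statement holds because $\tilde v$ is again a Ruelle cascade up to relabelling. Its Ghirlanda–Guerra identities say that the overlaps of one sample with the later samples form a Pólya urn sequence with base measure $\nu$.

## 2 Main abstract results

### 2.1 A bound that gives stability

By permutation symmetry, $\mathbb E g_e\hat\sigma_e$ does not depend on $e$. Since $\mathbb EH(\hat\sigma)\le n-1$, this gives
$$\mathbb E\,g_e\hat\sigma_e\le2/\sqrt n.\tag{2.1.1}$$

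**Proposition 2.1.1.** *For every pattern $\varepsilon$ and every pair $e$,*
$$1-c_e(\varepsilon)=\mathbb E|\hat\sigma_e-\hat\sigma'_e|\le\pi\sqrt{t(\varepsilon)} .$$

It will matter that the bound holds for each $e$, even when the noise is concentrated at the endpoints of $e$.

*Proof.* Let $\langle\cdot\rangle$ be the average with weights proportional to $e^{b\widetilde H}$, where $b<\infty$. Put $M(g)=\langle\sigma_e\rangle$, with $Z$ held fixed. For every pair $f$,
$$|\partial_fM|=\frac b{\sqrt n}\big|\langle\sigma_f(\sigma_e-M)\rangle\big|\le\frac b{\sqrt n}\langle|\sigma_e-M|\rangle=\frac b{\sqrt n}(1-M^2)=\partial_eM .$$
Choose $\vartheta_f\in[0,\pi/2]$ with $\cos\vartheta_f=1-\varepsilon_f$. Then $\vartheta_f^2\le\pi^2\varepsilon_f/4$. Join $g$ to $g'$ by the path
$$g_f(u)=\cos(u\vartheta_f)g_f+\sin(u\vartheta_f)g''_f,\qquad 0\le u\le1 .$$
At each time, the position is standard Gaussian. The velocity is independent of the position and has independent $N(0,\vartheta_f^2)$ coordinates. Therefore
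$$\mathbb E|M(g')-M(g)|\le\mathbb E\Big(\sum_f\vartheta_f^2(\partial_fM)^2\Big)^{1/2}\le\frac\pi2\sqrt{nt(\varepsilon)}\;\mathbb E\,\partial_eM=\frac\pi2\sqrt{nt(\varepsilon)}\;\mathbb E\,g_eM .$$
As $b\to\infty$, $M\to\hat\sigma_e$ almost surely. Now use (2.1.1). ∎

### 2.2 A criterion for chaos

Consider the following form of the multiple valley property, in which the window does not grow with $n$.

**(V)** *For every $K\in\mathbb N$ and $\delta>0$ there is $y<\infty$ such that, for all large $n$, with probability at least $1-\delta$ the set $\mathcal N_y$ contains $K$ points with pairwise $r\le\delta$.*

**Theorem 2.2.1.** *If* (V) *holds and $t_n:=t(\varepsilon^n)\to\infty$, then $\varphi_n(\varepsilon^n)\to0$.*

The idea is that all near-optimal states of the new problem are about equally correlated with the old optimizer. Many of them are nearly orthogonal, so the common value must be small.

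*Proof.* Fix $K$, $\delta$ and the corresponding $y$, and fix $t>0$. For large $n$ the pattern $\varepsilon=(t/t_n)\varepsilon^n$ is smaller than $\varepsilon^n$, so it suffices to bound $\varphi_n(\varepsilon)$. This pattern has size $t$, and all its entries are at most $t/t_n$. Define probability weights $w_e=\varepsilon_e/(nt)$ and the weighted overlap
$$V(\tau)=\sum_ew_e\hat\sigma_e\tau_e\in[-1,1].$$

*Step 1: $V$ controls the ordinary overlap.* Given two pairs $e,f$, let $\varepsilon^\circ$ be obtained from $\varepsilon$ by setting to zero the entries at all pairs that meet $e\cup f$. The deleted part has size at most $4t/t_n$. By (1.4.1) and Proposition 2.1.1, deleting it changes each of $c_e$ and $c_f$ by at most $2\pi\sqrt{t/t_n}$.

Some permutation of $e\cup f$ maps $e$ to $f$, and it preserves $\varepsilon^\circ$. Hence $c_e(\varepsilon^\circ)=c_f(\varepsilon^\circ)$. So all the numbers $c_e(\varepsilon)$ are within $o(1)$ of each other, and (1.4.2) gives
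$$\varphi_n(\varepsilon)\le\sum_ew_ec_e(\varepsilon)+o(1)=\mathbb EV(\hat\sigma')+o(1).\tag{2.2.1}$$

*Step 2: $V$ is nearly constant on $\mathcal N'_y$.* Condition on $(g,Z)$, so that $V$ is a fixed function. Let $F(s)=\max(\widetilde H'+sV)$. Adding $sV$ to $\widetilde H'$ is the same as replacing $g''$ by $g''+sv$, where
$$v_e=\frac{\sqrt n\,w_e\hat\sigma_e}{\sqrt{1-(1-\varepsilon_e)^2}},\qquad \|v\|_2^2\le n\sum_e\frac{w_e^2}{\varepsilon_e}=\frac1t .$$
Here pairs with $\varepsilon_e=0$ are omitted.

The derivative $F'(s)$ is the value of $V$ at the maximizer. So $\frac d{ds}\mathbb EF(s)=\mathbb Eh(g''+sv)$ for a function $h$ with $|h|\le1$. Differentiating the Gaussian density shows that this is Lipschitz in $s$ with constant $\|v\|_2$. Consequently, for $s>0$,
$$\mathbb E[F(s)+F(-s)-2F(0)]\le s^2/\sqrt t .$$
For $\tau,\tau'\in\mathcal N'_y$, the quantity in brackets is at least $s(V(\tau)-V(\tau'))-2y$. Taking $s=t^{1/4}$ gives
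$$\mathbb E\Big[\max_{\mathcal N'_y}V-\min_{\mathcal N'_y}V\Big]\le(2y+1)t^{-1/4}.\tag{2.2.2}$$

*Step 3: $V$ is small somewhere on $\mathcal N'_y$.* Let $\Omega$ be the event that $\mathcal N'_y$ contains $K$ points with pairwise $r\le\delta$. On $\Omega$, choose such a tuple $(\tau^1,\dots,\tau^K)$ uniformly at random. The choice uses only $\widetilde H'$, so its law is invariant under permutations of the sites. For $l\ne m$, the number $\mathbb E[1_\Omega\tau^l_e\tau^m_e]$ therefore equals its average over $e$, which is at most $\delta^2$. By the Cauchy–Schwarz inequality,
$$\mathbb E\Big[1_\Omega\frac1K\sum_lV(\tau^l)\Big]\le\Big(\sum_ew_e\,\mathbb E\Big[1_\Omega\Big(\frac1K\sum_l\tau^l_e\Big)^2\Big]\Big)^{1/2}\le\sqrt{K^{-1}+\delta^2}.$$

Since $\hat\sigma'\in\mathcal N'_y$, combining this with (2.2.1) and (2.2.2) gives
$$\limsup_n\varphi_n(\varepsilon^n)\le(2y+1)t^{-1/4}+\sqrt{K^{-1}+\delta^2}+\delta .$$
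Let $t\to\infty$, and then let $K\to\infty$ and $\delta\to0$. ∎

## 3 Multiple valleys in a bounded window

In this section we prove (V). We first compute the expected number of well-separated local maxima near the top of the landscape. We then turn this expectation into a statement that holds with high probability.

### 3.1 The expected number of peaks

For $\sigma\in\Sigma$ put $Y_\sigma(\tau)=\widetilde H(\sigma)-\widetilde H(\sigma\tau)$. Let $\psi:\Sigma\to\mathbb R$ satisfy $\psi(\mathbf 1)=0$. Call $\sigma$ a *$\psi$-peak* if $Y_\sigma\ge\psi$ everywhere. The law of $\widetilde H$ is invariant under translations of $\Sigma$, so
$$\Lambda_\beta(\psi):=\log\mathbb E\,\#\{\psi\text{-peaks}\}=\log\big(|\Sigma|\,\mathbb P(Y_{\mathbf 1}\ge\psi)\big).$$
For $\beta<\infty$, integrating out the Gumbel variables gives
$$e^{\Lambda_\beta(\psi)}=\mathbb E\sum_\sigma\frac{G(\sigma)}{\sum_\tau G(\sigma\tau)e^{\beta\psi(\tau)}} .\tag{3.1.1}$$
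We use (3.1.1) as the definition when $\beta<\infty$ and $\psi(\mathbf 1)\neq0$. Thus $\Lambda_\beta(\psi+c)=\Lambda_\beta(\psi)-\beta c$ for constants $c$.

**Lemma 3.1.1.** *The function $\Lambda_\beta$ is finite, nonincreasing and concave, and $\Lambda_\beta(0)=0$. If $\kappa(r)=(1-r^2)/2$, then $\Lambda_\beta(-u\kappa)\le u$ and $\Lambda_\beta(u\kappa)\ge-u-u^2$ for all $u\ge0$.*

*Proof.* The event $\{Y_{\mathbf 1}\ge\psi\}$ occurs when all the $g_e$ are large enough, so it has positive probability. The set of $(g,Z,\psi)$ on which it occurs is convex, and $(g,Z)$ has a log-concave density. Concavity follows from Prékopa's theorem [24]. Monotonicity is clear, and there is almost surely exactly one $0$-peak.

Let $u\in\mathbb R$. Tilting the law of $g$ by $e^{uH(\mathbf 1)/n}$ adds $u\kappa$ to $Y_{\mathbf 1}$. Hence
$$e^{\Lambda_\beta(-u\kappa)}=\mathbb E\exp\Big(\frac{uH(\hat\sigma)}n-\frac{u^2(n-1)}{4n^2}\Big).$$
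The derivative of $\Lambda_\beta(-u\kappa)$ at $u=0$ is $\mathbb EH(\hat\sigma)/n\in[-1,1]$. So concavity gives the first bound, and Jensen's inequality gives the second. ∎

**Theorem 3.1.2.** *Let $q\in(0,1)$ be a continuity point of $\gamma_\beta$. For every $s\in\mathbb R$,*
$$\Lambda_\beta(s1_{\{r\le q\}})\to-s\gamma_\beta(q).$$

We prove this by showing that the slope of any tangent plane to $\Lambda_\beta$ at such a point nearly minimizes the Parisi functional.

### 3.2 Tangent planes and the Parisi functional

**Proposition 3.2.1.** *Fix $L<\infty$. Let $1\le b\le Ln$, and let $\mu$ be a probability measure on $\mathcal R_n$ with $\mu\{1\}>0$ and $b\int(1-r)\,d\mu\le L$. Suppose that*
$$\Lambda_b(\theta)\le L-b\int\theta\,d\mu\qquad\text{for all }\theta:\mathcal R_n\to\mathbb R.\tag{3.2.1}$$
*Then, for all large $n$, there is a measure $\nu$ on $[0,1]$, obtained from $\mu$ by moving each atom by at most $2n^{-2/3}$, such that $\gamma(q)=b\,\nu[0,q]$ satisfies $\int_0^1\gamma\le L$ and*
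$$\mathcal P_b(\gamma)\le F_n(b)+Cn^{-1/6}\sqrt{\log n}.$$
*The constant $C$ and the lower bound on $n$ depend only on $L$.*

*Proof.* Let $k=\lceil n^{2/3}\rceil$ and $\hat r=1-(\lfloor k\sqrt{1-r}\rfloor/k)^2$. Then $0\le\hat r-r\le2\sqrt{1-r}/k$. Let $\nu$ be the image of $\mu$ under $r\mapsto\hat r$. It has atoms $q_0<\dots<q_p=1$ with $p\le k$. We have $\int_0^1\gamma=b\int(1-\hat r)\,d\mu\le L$ and
$$b\int(r-\hat r)^2\,d\mu\le4L/k^2.\tag{3.2.2}$$

Take the cascade (P3) for $\nu$, independent of $H$. Add to $H$ an independent $N(0,1/2)$ constant, so that its covariance is $nR^2/2$. This changes neither $G$ nor $F_n$. For $a=(\sigma,\alpha)$ with $\sigma\in\{-1,1\}^n$, put $v_a=v_\alpha$ and
$$H_u(a)=\sqrt u\,\big(H(\sigma)+\sqrt n\,z_0(\alpha)\big)+\sqrt{1-u}\sum_{i=1}^n\sigma_iz_i(\alpha),\qquad0\le u\le1 .$$
The covariance of this field is
$$C_u(a,a')=nR(\sigma,\sigma')q_{\alpha\alpha'}+nu\,\Delta(a,a'),\qquad\Delta(a,a')=\tfrac12\big(R(\sigma,\sigma')-q_{\alpha\alpha'}\big)^2 .$$
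Note that $\Delta\ge0$, $\Delta(a,a)=0$ and $C_u(a,a)=n$.

Let $\phi(u)=(bn)^{-1}\mathbb E\log\sum_av_ae^{bH_u(a)}$. By (P3),
$$\phi(0)-\phi(1)=\mathcal P_b(\gamma)-F_n(b).$$
We bound $-\phi'$ by estimating, from both sides, the quantity
$$T(u,s)=\mathbb E\sum_a\frac{v_ae^{bH_u(a)}}{\sum_{a'}v_{a'}e^{bH_u(a')-bs\Delta(a,a')}},\qquad s\ge0 .$$

*Step 1: a lower bound.* For $0<u<1$, let $W_a=\frac2n\partial_uH_u(a)$. Then
$$\operatorname{Var}W_a=\frac1{nu(1-u)},\qquad\operatorname{Cov}(W_a,H_u(a'))=\Delta(a,a').$$
Tilting by $e^{-sW_a}$ therefore shifts $H_u$ by $-s\Delta(a,\cdot)$. Apply this to each summand of $T$. With $\langle\cdot\rangle_u$ the Gibbs average for the weights $v_ae^{bH_u(a)}$, we obtain
$$T(u,s)=e^{-s^2/(2nu(1-u))}\,\mathbb E\langle e^{-sW_a}\rangle_u .$$
Since $\mathbb E\langle W_a\rangle_u=2\phi'(u)$, Jensen's inequality gives
$$\log T(u,s)\ge-2s\phi'(u)-\frac{s^2}{2nu(1-u)}.\tag{3.2.3}$$

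*Step 2: comparison with $u=1$.* Fix the weights $v$ and the index $a$. Absorb the numerator into the Gaussian law. The expectation of the $a$-th summand of $T(u,s)$ becomes
$$v_ae^{b^2n/2}\;\mathbb E\Big[\Big(\sum_{a'}v_{a'}\exp\big(bH_u(a')+b^2C_1(a,a')-b\{s+bn(1-u)\}\Delta(a,a')\big)\Big)^{-1}\Big].$$
For positive weights $\omega_i$, the function $x\mapsto(\sum_i\omega_ie^{bx_i})^{-1}$ has nonnegative mixed second derivatives. The field $H_1$ has the same variances as $H_u$, and its covariances are at least as large. By the Slepian–Kahane inequality, replacing $H_u$ by $H_1$ can only increase the expectation. To justify this for a countable sum, restrict $a'$ to finite sets containing $a$ and use dominated convergence.

Undoing the change of measure at $u=1$ gives $T(u,s)\le T(1,s+bn(1-u))$. Since $T$ is nondecreasing in $s$,
$$T(u,s)\le T(1,s_*)\qquad\text{for }0\le s\le n,\quad\text{where }s_*=(1+b)n.\tag{3.2.4}$$

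*Step 3: an upper bound at $u=1$.* Here the Gibbs measure is the product of the SK measure and the independent weights $\tilde v$. Let $D$ be the Dirichlet vector in (P3), and define $\theta_D$ on $\mathcal R_n$ by
$$e^{b\theta_D(r)}=\sum_jD_je^{-bs_*(r-q_j)^2/2}.$$
The SK measure is symmetric under $\sigma'\mapsto-\sigma'$. So replacing $R$ by $|R|$ in the denominator of $T$ multiplies that denominator by at most $2$. By (3.1.1) and (3.2.1),
$$T(1,s_*)\le2\,\mathbb Ee^{\Lambda_b(\theta_D)}\le2e^L\,\mathbb E\exp\Big(-b\int\theta_D\,d\mu\Big).$$
Put $\eta=e^{-bs_*/2}$. We always have $e^{b\theta_D(r)}\ge\eta$. Hence, if $\hat r=q_j$,
$$e^{b\theta_D(r)}\ge(D_j\vee\eta)\,e^{-bs_*(r-\hat r)^2/2}.$$
Using (3.2.2) and Lemma 5.1.1, we get
$$\log T(1,s_*)\le L+\log10+\frac{2Ls_*}{k^2}+(k+1)\log\Big(3+\frac{bs_*}2\Big)\le B:=Cn^{2/3}\log n .\tag{3.2.5}$$

*Step 4: conclusion.* Take $s=\sqrt{2nBu(1-u)}$, which is at most $n$ for large $n$. Then (3.2.3)–(3.2.5) give
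$$-\phi'(u)\le\sqrt{\frac B{2nu(1-u)}} .$$
Integrating over $u$ yields $\phi(0)-\phi(1)\le\pi\sqrt{B/(2n)}$. ∎

*Proof of Theorem 3.1.2.* Restrict $\Lambda_\beta$ to functions $\theta$ on $\mathcal R_n$ with $\theta(1)=0$, and take a tangent plane at $\theta_s=s1_{\{r\le q\}}$. By Lemma 3.1.1, there is a nonnegative measure $m=m_s$ on $\mathcal R_n\setminus\{1\}$ such that, for all these $\theta$,
$$\Lambda_\beta(\theta)\le A-\int\theta\,dm,\qquad A=\Lambda_\beta(\theta_s)+s\,m[0,q].\tag{3.2.6}$$

We first bound $A$ and $a:=\int\kappa\,dm$. Let $\ell=2|s|/(1-q^2)$, so that $|\theta_s|\le\ell\kappa$. By Lemma 3.1.1, $A\le\ell+\ell a$. Taking $\theta=(\ell+1)\kappa$ in (3.2.6) gives
$$-(\ell+1)-(\ell+1)^2\le\ell-a .$$
So $a$ and $A$ are bounded above, uniformly in $n$. Since $1-r\le2\kappa$, so is $\int(1-r)\,dm$. Since $\kappa\ge1/n$ on the support of $m$, its total mass satisfies $|m|\le Cn$.

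Next we choose $b>|m|$ such that, whenever $\theta(1)=0$,
$$\Lambda_b(\theta)\le A+\log2-\int\theta\,dm.\tag{3.2.7}$$
If $\beta<\infty$, take $b=\beta$. Differentiating (3.1.1) shows that $|m|<\beta$.

If $\beta=\infty$, take $b=2|m|+n\le Cn$. Let $Y=Y_{\mathbf 1}$ be the zero-temperature field. Keeping only the largest term in the denominator of (3.1.1), we find
$$e^{\Lambda_b(\theta)}\le|\Sigma|\,\mathbb Ee^{-b\max(\theta-Y)}=\int_0^\infty be^{-bu}\,e^{\Lambda_\infty(\theta-u1_{\{r<1\}})}\,du\le\frac b{b-|m|}\,e^{A-\int\theta\,dm}.$$
This gives (3.2.7).

In both cases $\mu=m/b+(1-|m|/b)\delta_1$ satisfies the hypotheses of Proposition 3.2.1, with $L$ independent of $n$. Here (3.2.1) follows by applying (3.2.7) to $\theta-\theta(1)$. Let $\gamma^n$ be the function given by that proposition.

When $\beta=\infty$, we have $\mathcal P_\infty(\gamma^n)\le\mathcal P_b(\gamma^n)$ and $F_n(b)\le F_n(\infty)+b^{-1}\log2$. So, in both cases, (P1) gives
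$$\limsup_n\mathcal P_\beta(\gamma^n)\le\mathcal P_\beta(\gamma_\beta).$$
By Lemma 5.2.1, $\gamma^n\to\gamma_\beta$ at the continuity points in $(0,1)$. The atoms were moved by $o(1)$, so
$$m_s[0,q]\to\gamma_\beta(q)\qquad\text{for every fixed }s.$$

Finally, evaluate the tangent plane at $\theta_s$ at the point $0$, and the tangent plane at $0$ at the point $\theta_s$. This gives
$$-s\,m_s[0,q]\le\Lambda_\beta(\theta_s)\le-s\,m_0[0,q],$$
and both sides tend to $-s\gamma_\beta(q)$. ∎

### 3.3 From the expected number to a typical landscape

Fix a continuity point $q\in(0,1/2)$ of $\gamma_\beta$, fix $x>0$, and put $\theta=-x1_{\{r\le q\}}$. We compare two laws for a random function $Y:\Sigma\to[0,\infty)$.

- $\mathbb P_0$ is the law of $Y_{\mathbf 1}$ given $Y_{\mathbf 1}\ge0$. This is the law of $Y_{\hat\sigma}$, the landscape seen from its maximum.
- $\mathbb P_x$ is the law of $Y_{\mathbf 1}-\theta$ given $Y_{\mathbf 1}\ge\theta$. This law is biased by the number of $\theta$-peaks.

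Write $S_y=\{\tau:Y(\tau)\le y\}$. Under $\mathbb P_0$, this set has the law of the translate $\hat\sigma\mathcal N_y$. Under $\mathbb P_x$, it is easy to find many valleys. We show that the geometry of the sets $S_y$ is asymptotically the same under the two laws.

**Lemma 3.3.1.** *Let $(\mathbb Q,\mathbb Q')$ be either $(\mathbb P_0,\mathbb P_x)$ or $(\mathbb P_x,\mathbb P_0)$. For each $\lambda\in(0,1)$,*
$$\mathbb Q'\big(Y\ge(1-\lambda)\psi\big)\ge\mathbb Q(Y\ge\psi)-o(1),$$
*uniformly over all $\psi:\Sigma\to[0,\infty)$ with $\psi(\mathbf 1)=0$.*

*Proof.* Write $\Lambda=\Lambda_\beta$. Then
$$\log\mathbb P_0(Y\ge\psi)=\Lambda(\psi),\qquad\log\mathbb P_x(Y\ge\psi)=\Lambda(\psi+\theta)-\Lambda(\theta).$$
By Theorem 3.1.2, $\Lambda(c\theta)=c\Lambda(\theta)+o(1)$ for each fixed $c\in\mathbb R$. Concavity now gives
$$\Lambda((1-\lambda)\psi+\theta)\ge(1-\lambda)\Lambda(\psi)+\lambda\Lambda(\theta/\lambda)=(1-\lambda)\Lambda(\psi)+\Lambda(\theta)+o(1),$$
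$$\Lambda((1-\lambda)\psi)\ge(1-\lambda)\Lambda(\psi+\theta)+\lambda\Lambda\big(-\tfrac{1-\lambda}\lambda\theta\big)=(1-\lambda)\big(\Lambda(\psi+\theta)-\Lambda(\theta)\big)+o(1).$$
The errors do not depend on $\psi$. Exponentiate and use $p^{1-\lambda}\ge p$ for $p\in[0,1]$. ∎

Let $X$ be a centered Gaussian field on $\Sigma$ with covariance $R^2$, independent of everything else. Its canonical metric is $\rho=(2-2R^2)^{1/2}$. For $S\subseteq\Sigma$, let $w(S)=\mathbb E_X\max_SX$ be the Gaussian width.

**Lemma 3.3.2.** *For each $y>0$, the variables $w(S_y)$ are tight under both $\mathbb P_0$ and $\mathbb P_x$.*

*Proof.* The field $H+X$ has the same increments in law as $\sqrt{1+2/n}\,H$. So
$$\mathbb E\max(\widetilde H+X)-\mathbb E\max\widetilde H\le n^{-1}\mathbb E\max H\le1 .$$
Under $\mathbb P_0$, the nonnegative variable $\max(X-X(\mathbf 1)-Y)$ therefore has mean at most $1$. Let $\psi=(X-X(\mathbf 1)-u)_+$ with $u>0$. By Markov's inequality, $\mathbb P_0(Y\ge\psi)\ge1-1/u$. Apply Lemma 3.3.1 conditionally on $X$. Under either law, $Y\ge\psi/2$ with probability at least $1-1/u-o(1)$. On that event,
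$$\max_{S_y}(X-X(\mathbf 1))\le2y+u .$$
Given $Y$, the left side has mean $w(S_y)$ and variance at most $2$. If $w(S_y)>2y+u+2$, Chebyshev's inequality shows that the display fails with conditional probability at least $1/2$. Hence $w(S_y)>2y+u+2$ has probability at most $2/u+o(1)$. ∎

**Theorem 3.3.3.** *For every $K\in\mathbb N$,*
$$\liminf_n\mathbb P\big(\mathcal N_{2x+1}\text{ contains }K\text{ points with pairwise }r\le2q\big)\ge1-Ke^{-x\gamma_\beta(q)} .$$
*In particular, by* (P2), *property* (V) *holds.*

*Proof.* *Step 1: valleys under $\mathbb P_x$.* Let $N$ be the number of $\theta$-peaks. By translation invariance and Theorem 3.1.2,
$$\mathbb P(N<K\mid\mathbf 1\text{ is a }\theta\text{-peak})=\frac{\mathbb E[N;N<K]}{\mathbb EN}\le Ke^{-x\gamma_\beta(q)}+o(1).$$
Two distinct $\theta$-peaks with $r>q$ would have equal values of $\widetilde H$, which has probability zero. If $\mathbf 1$ and $\tau$ are both $\theta$-peaks, then $Y_{\mathbf 1}(\tau)\le x$, and so $Y_{\mathbf 1}(\tau)-\theta(\tau)\le2x$. Thus, with $\mathbb P_x$-probability at least $1-Ke^{-x\gamma_\beta(q)}-o(1)$, the set $S_{2x}$ contains $K$ points at pairwise $\rho$-distance at least $\rho_q:=(2-2q^2)^{1/2}$.

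*Step 2: reduction to finitely many cells.* Fix $\eta\in(0,1/2)$ so small that $\rho\ge\rho_q-4\eta$ implies $r\le2q$. Let $X_1,\dots,X_d$ be independent copies of $X$, and define
$$\Pi(\tau)=d^{-1/2}\big(X_i(\tau)-X_i(\mathbf 1)\big)_{i\le d}\in\mathbb R^d .$$
The matrix deviation inequality [28, Theorem 9.1.1] says that, for every $S\subseteq\Sigma$,
$$\mathbb E\max_{\tau,\tau'\in S}\Big|\,\|\Pi(\tau)-\Pi(\tau')\|_2-\rho(\tau,\tau')\Big|\le Cw(S)/\sqrt d .$$
Call $(Y,\Pi)$ *good* if this maximum is at most $\eta$ for $S=S_{2x+1}$. By Lemma 3.3.2, we can fix $d$ so that $(Y,\Pi)$ is good with probability at least $1-\eta$ under both laws, for all large $n$. On the good event, $\Pi(S_{2x+1})$ lies in the ball of radius $2$ about the origin.

Partition that ball into cells $Q_1,\dots,Q_M$ of diameter at most $\eta$. Put
$$\xi_j=\min\{Y(\tau):\Pi(\tau)\in Q_j\}\in[0,\infty],$$
with $\min\emptyset=\infty$. The number $M$ does not depend on $n$.

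*Step 3: the cell minima have the same limits.* Take any deterministic sequence of realizations of $\Pi$. Pass to a subsequence along which the laws of $\xi$ under $\mathbb P_0$ and $\mathbb P_x$ converge on the compact space $[0,\infty]^M$. We claim that the two limits agree.

The coordinate of the cell containing the origin is identically zero. Let $h\in[0,\infty)^M$ vanish in that coordinate. Then $\{\xi\ge h\}$ is an event of the form $\{Y\ge\psi\}$. Also, $\{\xi\ge(1-\lambda)h\}$ contains a relatively open neighborhood of $\{\xi\ge h\}$. Let $\mathcal L,\mathcal L'$ be the two limits, in either order. Lemma 3.3.1 and the portmanteau theorem give
$$\mathcal L'\big(\xi\ge(1-\lambda)^2h\big)\ge\mathcal L(\xi\ge h).$$
Let $\lambda\to0$ and use both orders. The two limits agree on all upper orthants, which proves the claim.

*Step 4: conclusion.* Call a $K$-tuple of cells *separated* if its cells are at pairwise distance at least $\rho_q-3\eta$. Let $\mathcal A$ be the event that some separated tuple has all $\xi_j\le2x$. Let $\mathcal B$ be the event that some separated tuple has all $\xi_j<2x+1$.

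As subsets of $[0,\infty]^M$, $\mathcal A$ is closed, $\mathcal B$ is open, and $\mathcal A\subseteq\mathcal B$. By Step 3, $\mathbb P_x(\mathcal A)\le\mathbb P_0(\mathcal B)+o(1)$ uniformly in $\Pi$, and hence also after averaging over $\Pi$.

On the good event, the $K$ points of Step 1 make $\mathcal A$ occur. Also on the good event, $\mathcal B$ yields $K$ points of $S_{2x+1}$ at pairwise distance at least $\rho_q-4\eta$. So the probability in the statement is at least $1-Ke^{-x\gamma_\beta(q)}-2\eta-o(1)$. Let $\eta\to0$. ∎

## 4 The threshold and its applications

### 4.1 Proof of Theorem 1.4.1

We first record two facts. Since $\mathbb E[g_e\mid g']=(1-\varepsilon_e)g'_e$, the bound (2.1.1) gives
$$\mathbb E[H(\hat\sigma)-H(\hat\sigma')]=\mathbb E[H'(\hat\sigma')-H(\hat\sigma')]=\frac1{\sqrt n}\sum_e\varepsilon_e\,\mathbb Eg_e\hat\sigma_e\le2t(\varepsilon).\tag{4.1.1}$$
Also, by Lemma 3.3.2 and Sudakov's inequality, the covering numbers of $\mathcal N_y$ are tight at every fixed radius. For $\beta=\infty$ this is a result of [10].

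*Part (a).* The lower bound is monotonicity. For the upper bound, let $M_e=\mathbb E[\hat\sigma_e\mid g]$. By Jensen's inequality and Proposition 2.1.1,
$$\mathbb E[M_e^2-M_eM'_e]\le\mathbb E|M_e-M'_e|\le\pi\sqrt{t(\varepsilon)} .$$
Now average over the pairs $e$.

*Part (b).* If $t(\varepsilon^n)\to\infty$, then $\varphi_n(\varepsilon^n)\to0$ by Theorems 2.2.1 and 3.3.3. For the converse, fix $T>0$. We show that $\varphi_n(\varepsilon)$ is bounded away from zero for large $n$, uniformly over $t(\varepsilon)\le T$.

Suppose first that $\beta=\infty$. Let
$$g^l_e=\sqrt{1-\varepsilon_e}\,g^\circ_e+\sqrt{\varepsilon_e}\,h^l_e,\qquad l=0,1,2,$$
where $g^\circ,h^0,h^1,h^2$ are independent copies of $g$. Any two of the $g^l$ have the joint law of $(g,g')$. Let $\hat\sigma^l$ be the ground states, and let $\mathcal N$ be the set $\mathcal N_{8T}$ for $g^0$. By (4.1.1), $\mathbb P(\hat\sigma^1\in\mathcal N)\ge3/4$.

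By tightness, there is $K=K(T)$ such that, with probability at least $3/4$, $\mathcal N$ splits into $K$ parts with $r\ge1/2$ within each part. Let $P$ be the indicator of this event times $\mathbb P(\hat\sigma^1\in\mathcal N\mid g^\circ,h^0)$. Then $\mathbb EP\ge1/2$. Given $(g^\circ,h^0)$, the states $\hat\sigma^1$ and $\hat\sigma^2$ are i.i.d. So they lie in the same part with probability at least $\mathbb EP^2/K\ge1/(4K)$. Hence $\varphi_n(\varepsilon)\ge1/(16K)$.

Now let $\beta<\infty$. The two free energies have the same mean, so (4.1.1) gives $\mathbb E\,\mathrm{KL}(G'\|G)\le2\beta T$. Consider the laws $\mathbb Q'=\mathbb E[G'\otimes G']$ and $\mathbb Q=\mathbb E[G\otimes G']$ on $\Sigma^2$. By convexity of relative entropy, $\mathrm{KL}(\mathbb Q'\|\mathbb Q)\le2\beta T$. By (P2), there is $c>0$ such that $\mathcal A=\{R^2\ge c\}$ has $\mathbb Q'(\mathcal A)\ge c$ for large $n$. The entropy inequality
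$$\mathbb Q'(\mathcal A)\log\frac1{\mathbb Q(\mathcal A)}\le\mathrm{KL}(\mathbb Q'\|\mathbb Q)+\log2$$
then gives $\varphi_n(\varepsilon)\ge c\,e^{-(2\beta T+1)/c}$.

*Part (c).* One direction is part (a). For the other, suppose that along a subsequence $t(\varepsilon^n)\ge c>0$, while $\delta_n:=\varphi_n(0)-\varphi_n(\varepsilon^n)\to0$. Choose integers $m_n\to\infty$ with $m_n\delta_n\to0$.

Let $\varepsilon^{n,1},\dots,\varepsilon^{n,m_n}$ be images of $\varepsilon^n$ under permutations of the sites. Define $\bar\varepsilon^n$ by $1-\bar\varepsilon^n=\prod_l(1-\varepsilon^{n,l})$. By (1.4.1) and symmetry,
$$\varphi_n(0)-\varphi_n(\bar\varepsilon^n)\le m_n\delta_n\to0 .$$
If the permutations are independent and uniform, the expected size of $\bar\varepsilon^n$ is at least
$$\frac{n-1}2\Big[1-\Big(1-\frac{2c}{n-1}\Big)^{m_n}\Big]\to\infty .$$
So some deterministic choice has $t(\bar\varepsilon^n)\to\infty$. Part (b) then gives $\varphi_n(0)\to0$ along the subsequence, contradicting (P2). ∎

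### 4.2 Stability in the sense of Chatterjee and Ray

Let $\beta=\infty$. Take $m_n\to\infty$ blocks, each consisting of $k_n$ pairs. Let $\hat\sigma^{(l)}$ be the ground state after the $l$-th block is resampled, using independent copies for different blocks.

In the terminology of [10], the problem is *stable under small perturbations* if for each $\delta>0$ there is $K$ with the following property. For large $n$, with probability at least $1-\delta$, some $K$ balls of radius $\delta$ in normalized Hamming distance contain all but a fraction $\delta$ of the $\hat\sigma^{(l)}$.

**Corollary 4.2.1.** *The SK ground state is stable in this sense if and only if $k_n=O(n)$.*

So the blocks of size $n-1$ treated in [10] are of the largest possible order.

*Proof.* If $k_n\le Tn$, then by (4.1.1) the expected fraction of the $\hat\sigma^{(l)}$ outside $\mathcal N_y$ is at most $2T/y$. Stability follows from Markov's inequality and the tightness of the covering numbers, as in [10].

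Now suppose that $k_n/n\to\infty$ along a subsequence. Any two of the perturbed problems differ by resampling the union of two blocks. By Theorem 1.1.1, which holds for every sequence of sets, the expected fraction of pairs $(l,l')$ with $r(\hat\sigma^{(l)},\hat\sigma^{(l')})\ge1/2$ tends to zero. But stability with $\delta=1/8$ would force this fraction to be at least $(7/8)^2/K$ with probability at least $7/8$. ∎

### 4.3 Non-Gaussian couplings

At positive temperature, the threshold for chaos does not depend on the Gaussian assumption. The next result covers $\pm1$ couplings, for example. Its proof does not extend to $\beta=\infty$.

**Corollary 4.3.1.** *Let $1<\beta<\infty$. Suppose that the couplings are i.i.d. with mean $0$, variance $1$ and third moment $0$, and that $\mathbb Ee^{c|g_e|}<\infty$ for some $c>0$. Resample the couplings in a deterministic set $J_n$. The mean squared overlap between the two Gibbs measures tends to zero if and only if $|J_n|/n\to\infty$.*

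*Proof.* The quantity $\Psi=\sum_{\sigma,\tau}G(\sigma)G'(\tau)R(\sigma,\tau)^2$ is a function of at most $n^2$ independent variables. Regard it as a function of one of them, $x$. Since $R^2\ge0$, differentiating the Gibbs weights gives $|\Psi^{(j)}(x)|\le Cn^{-j/2}\Psi(x)$ for $j\le4$. In particular, $|\log\Psi(x)-\log\Psi(0)|\le C|x|/\sqrt n$.

Expand $\Psi$ to third order at $0$. The first three moments of $x$ are those of a standard Gaussian. So replacing $x$ by a Gaussian variable multiplies $\mathbb E\Psi$ by $1+O(n^{-2})$. After all the replacements, we find that $\mathbb E\Psi$ is within a constant factor of its Gaussian counterpart. Now apply Theorem 1.4.1(b). ∎

## 5 Appendix

### 5.1 A Dirichlet integral

**Lemma 5.1.1.** *Let $D$ be Dirichlet$(\nu_0,\dots,\nu_p)$ with $\sum_j\nu_j=1$, and let $\eta\in(0,1)$. Then*
$$\mathbb E\prod_j(D_j\vee\eta)^{-\nu_j}\le5\big(3+\log(1/\eta)\big)^{p+1}.$$

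*Proof.* Write $D_j=\zeta_j/S$, where the $\zeta_j$ are independent Gamma$(\nu_j)$ variables and $S$ is their sum. Then $S$ is standard exponential and independent of $D$. On $\{S\ge1\}$ we have $D_j\vee\eta\ge(\zeta_j\vee\eta)/S$. Hence
$$\mathbb E[S^{-1};S\ge1]\;\mathbb E\prod_j(D_j\vee\eta)^{-\nu_j}\le\prod_j\mathbb E(\zeta_j\vee\eta)^{-\nu_j}.$$
The first factor on the left exceeds $1/5$. Each factor on the right is at most
$$\frac1{\Gamma(1+\nu_j)}+\frac1{\Gamma(\nu_j)}\int_\eta^\infty\frac{e^{-x}}x\,dx\le3+\log(1/\eta).\qquad∎$$

### 5.2 Near-minimizers of the Parisi functional

**Lemma 5.2.1.** *Suppose that $\gamma^n\in\mathcal U_\beta$, that $\sup_n\int_0^1\gamma^n<\infty$, and that $\limsup_n\mathcal P_\beta(\gamma^n)\le\mathcal P_\beta(\gamma_\beta)$. Then $\gamma^n\to\gamma_\beta$ at every continuity point of $\gamma_\beta$ in $(0,1)$.*

*Proof.* We have $\gamma^n(q)\le C/(1-q)$. By Helly's theorem and Fatou's lemma, every subsequence has a further subsequence converging to some $\gamma\in\mathcal U_\beta$ at its continuity points in $(0,1)$. By uniqueness of the minimizer, it suffices to show that $\mathcal P_\beta(\gamma)\le\liminf_n\mathcal P_\beta(\gamma^n)$ along this subsequence. For $\beta<\infty$ this is clear, since the convergence holds in $L^1$ and $\mathcal P_\beta$ is Lipschitz on $L^1$.

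For $\beta=\infty$ we use a cancellation observed in [6]. Fix a control $u$ and $a<1$, and put
$$X^n=B_a+\int_0^a\gamma^n(q)u_q\,dq,\qquad I_n=\int_a^1\gamma^n(q)\,dq .$$
Use the control equal to $u$ on $[0,a]$ and to $\operatorname{sign}X^n$ afterwards, with $\operatorname{sign}0=1$. The expected terminal reward is at least $\mathbb E|X^n|+I_n$, and the running cost on $[a,1]$ is at most $I_n$. So
$$\mathcal P_\infty(\gamma^n)\ge\mathbb E\Big[|X^n|-\frac12\int_0^a\gamma^n(q)(u_q^2+q)\,dq\Big].$$
Let $n\to\infty$, then let $a\to1$, and finally take the supremum over $u$. ∎
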